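\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=0.8in]{geometry}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{Z}_{\geq 0}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\modd}{\text{-}\mathrm{mod}}
\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Loc}{Loc}
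\DeclareMathOperator{\Ch}{CC}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Quantized Quiver Varieties with Singular Parameters]{Finite Dimensional Representations of Quantized Quiver Varieties with Singular Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the finite dimensional irreducible representations of a quantized Nakajima quiver variety of finite or affine type at every parameter, including those of infinite homological dimension. As Bezrukavnikov and Losev predicted, the Grothendieck group is the quotient of the one for regular parameters by a sum of contributions of single hyperplanes. In particular, we obtain the count for spherical symplectic reflection algebras of wreath products at all aspherical parameters. For any quiver without loops and any dominant integral parameter, the answer is a tensor product multiplicity. The main tool is a formula expressing dimensions of representations through degrees of varieties of maps between injective modules over a preprojective algebra.
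\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantized Nakajima quiver variety $\cA_\lambda(v,w)$ is an algebra attached to a quiver $Q$, a dimension vector $v$, a framing $w$ and a parameter $\lambda\in\CC^{Q_0}$ (see Section \ref{qqv}). When $Q$ is affine, $v=n\delta$ and $w=\epsilon_0$, it is the spherical subalgebra $eH_{\mathbf c}e$ of the symplectic reflection algebra of a wreath product \cite{eggo}. Cyclic quivers give the cyclotomic rational Cherednik algebras. In this article $Q$ has no loops and $w\neq0$.

The parameter $\lambda$ is {\it regular} if $\cA_\lambda(v,w)$ has finite homological dimension, and {\it singular} otherwise. For $eH_{\mathbf c}e$, singular means aspherical. Let $\fg(Q)$ be the Kac--Moody algebra of $Q$, with Weyl group $W$, simple roots $\epsilon_i$ and fundamental weights $\omega_i$. Set $\omega=\sum w_i\omega_i$ and $\nu=\omega-\sum v_i\epsilon_i$, and let $L_\omega$ be the irreducible module of highest weight $\omega$. Denote by $\Delta_\lambda$ the set of positive real roots $\beta$ with $\lambda\cdot\beta\in\ZZ$. Let $\fa\subseteq\fg(Q)$ be generated by the Cartan subalgebra and the root vectors $e_\beta,f_\beta$ for $\beta\in\Delta_\lambda$, and let $L^\fa_\omega\subseteq L_\omega$ be the $\fa$-submodule generated by the extremal weight spaces. For $Q$ of finite or affine type and regular $\lambda$, Bezrukavnikov--Losev \cite{bl} and Losev \cite{lperv} proved that the complexified Grothendieck group of finite dimensional modules is the weight space $L^\fa_\omega[\nu]$.

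At a singular parameter some of these modules disappear. At the end of \cite{bl} it is conjectured that the part which disappears is a sum of contributions, one for each singular hyperplane through $\lambda$. Zhao \cite{zhao} treated Grassmannians, and cyclotomic Cherednik algebras at a Weil generic point of one aspherical hyperplane. Finite type A can be studied through finite W-algebras \cite{bk,wwy}, and the analogous problem for the Jordan quiver is solved in \cite{lgies}. In affine type A the singular locus is known \cite{dg,lloc}. This does not say which modules disappear where several hyperplanes meet.

To state the answer, let $\langle\alpha,\beta\rangle=\sum_i\alpha_i\beta_i-\sum_{a\in Q_1}\alpha_{t(a)}\beta_{h(a)}$ be the Euler form and $(\cdot,\cdot)$ its symmetrization. We view weights as functions on the root lattice, so that $\nu(\beta)=w\cdot\beta-(v,\beta)$, and we put
\begin{equation}\label{etaxi}
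\eta(\beta)=\lambda\cdot\beta+\langle v,\beta\rangle,\qquad \xi=\eta+\nu .
\end{equation}
We define the following subspaces of $L^\fa_\omega[\nu]$.
\begin{itemize}
\item For $\beta\in\Delta_\lambda$, decompose $L^\fa_\omega$ under the $\mathfrak{sl}_2$ generated by $e_\beta,f_\beta$. Then $K_\beta$ is the weight $\nu$ part of the sum of the components with highest weight greater than $|\eta(\beta)|+|\xi(\beta)|$.
\item If $Q$ is affine and $\eta(\delta)$ is a rational number with $-w\cdot\delta<\eta(\delta)<0$, then $K_\delta=\sum_{k>0}\fa_{-k\delta}L^\fa_\omega[\nu+k\delta]$. Otherwise $K_\delta=0$.
\end{itemize}

\begin{theorem}\label{main}
Let $Q$ be of finite or affine type, and let $v,w,\lambda$ be arbitrary. Then
$$K_0(\cA_\lambda(v,w)\modd_{\fin})\cong L^\fa_\omega[\nu]\Big/\Big(K_\delta+\sum_{\beta\in\Delta_\lambda}K_\beta\Big).$$
The same holds for every quiver without loops if $\eta(\beta)\geq0$ for all but finitely many $\beta\in\Delta_\lambda$.
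\end{theorem}

The subspace $K_\beta$ is cut out by a condition depending only on the hyperplane through $\lambda$ parallel to $\ker\beta$. So this is the predicted description, with each contribution made explicit. We also determine which simples survive, and their dimensions (Theorem \ref{simples} and Proposition \ref{demazure}). For wild quivers and the remaining parameters we do not obtain a closed count.

\begin{cor}\label{tensor}
Let $Q$ be any quiver without loops, and suppose that $\eta$ and $\eta+\nu$ are dominant integral. Then the number of finite dimensional irreducible $\cA_\lambda(v,w)$-modules is the multiplicity of $L_{\eta+\nu}$ in $L_\eta\otimes L_\omega$.
\end{cor}

Here is the idea of the proof. A finite dimensional simple module is the space of invariants of a simple twisted equivariant $D$-module, and these $D$-modules are labeled by a canonical basis. The problem is to decide when the invariants vanish. Their dimension is given by a residue, which is a sum with signs. We rewrite it as a sum of degrees of maps, one for each component of a characteristic cycle. No cancellation is then possible, and the problem becomes one of generic finiteness. A Schur complement argument shows that generic finiteness does not depend on the framing. Letting the framing grow, we are left with the annihilator of an extremal vector. The subspaces $K_\beta$ and $K_\delta$ come from the defining relations of the corresponding Demazure module.

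Section \ref{prelim} fixes the notation and collects known facts. Sections \ref{adm} and \ref{dim} are preparatory: they label the $D$-modules and compute the residue. There we follow Lusztig's construction of canonical bases \cite{lu}, and the reduction to integral roots is in the spirit of \cite{ly}. Section \ref{nonvan} contains the non-vanishing theorem, which is the heart of the article. In Section \ref{K0} we deduce Theorem \ref{main} and give examples.

\section{Quantized quiver varieties and canonical bases}\label{prelim}
In this section we recall the algebras, the root combinatorics and the vertex operators used below.

\subsection{Quantized Nakajima quiver varieties}\label{qqv}
Let $R=\bigoplus_a\Hom(V_{t(a)},V_{h(a)})\oplus\bigoplus_i\Hom(V_i,W_i)$ and $G=\prod_i\GL(V_i)$, with moment map $\mu:T^*R\to\fg^*$. For $x\in\fg$, let $x_R$ be the induced derivation of $\CC[R]$, and set $\lambda(x)=\sum\lambda_i\operatorname{tr}x_i$. A $D(R)$-module $M$ is {\it $(G,\lambda)$-equivariant} if it has a compatible rational $G$-action with differential $x_R-\lambda(x)$. We write $M^{G,\theta}$ for the semi-invariants of a character $\theta$. They are the invariants of the $(G,\lambda+\theta)$-equivariant module $M\otimes\theta^{-1}$.

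Put $\cA^0_\lambda=[D(R)/D(R)\{x_R-\lambda(x)\}]^G$. The functor $M\mapsto M^G$ is represented by a projective object. Hence, for simple $M$, the $\cA^0_\lambda$-module $M^G$ is either zero, or simple and determines $M$.

For generic $\theta$, the same reduction over the $\theta$-semistable locus gives a sheaf $\cA^\theta_\lambda$ on the quiver variety $\cM^\theta(v,w)$. By definition $\cA_\lambda(v,w)=\Gamma(\cA^\theta_\lambda)$. This algebra receives a homomorphism from $\cA^0_\lambda$. Let $\rho:\cM^\theta(v,w)\to\cM^0(v,w)$ be the natural projective morphism. We use the following facts from \cite[Section 2]{bl} and \cite{bpw}.
\begin{itemize}
\item[(A1)] Microlocalizing to the semistable locus and taking invariants is a quotient functor $\pi^\theta$ from finitely generated equivariant modules to coherent $\cA^\theta_\lambda$-modules.
\item[(A2)] $R\Gamma\circ L\Loc$ is the identity, and $L\Loc$ sends finite dimensional modules to complexes with cohomology supported on $\rho^{-1}(0)$.
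\item[(A3)] The algebra $\cA_\lambda(v,w)$ depends only on the graph of $Q$ and on $(\omega,\nu,\eta)$. It does not change when an element of $W$ is applied to both $\nu$ and $\eta$. Replacing $(\eta,\xi)$ by $(-\xi,-\eta)$ gives the opposite algebra.
\end{itemize}
In \cite{bl}, (A3) is stated in terms of the period of the quantization, which is $\frac12(\eta+\xi)$.

\subsection{Integral roots}\label{roots}
Let $\Pi=\Pi_\lambda$ be the set of $\beta\in\Delta_\lambda$ such that $s_\beta$ permutes $\Delta_\lambda\setminus\{\beta\}$. We refer to \cite[Section 2]{kt} for its properties. The matrix $((\beta,\beta'))_{\beta,\beta'\in\Pi}$ is a generalized Cartan matrix. Let $\fk$ be its Kac--Moody algebra. Its positive real roots map onto $\Delta_\lambda$, and $[\fk,\fk]$ maps onto $[\fa,\fa]$. The set $\Pi$ can be infinite. Only finitely many of its elements matter for a given dimension vector, and we drop the others when convenient.

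Call a simple reflection $s_i$ {\it non-integral} if $\lambda_i\notin\ZZ$. In this case $s_i\Pi_\lambda=\Pi_{s_i\lambda}$. If $\beta\in\Pi$, $\beta\ne\epsilon_i$ and $(\beta,\epsilon_i)>0$, then $\epsilon_i\notin\Pi$, so $s_i$ is non-integral. Thus every $\beta\in\Pi$ is carried to a simple root by a sequence of non-integral reflections.

Let $U$ be the enveloping algebra of the negative part of $\fk$, and let $*$ be its anti-involution fixing the generators $f_\beta$. For a $\fk$-dominant weight $\omega'$, put $J_{\omega'}=\sum_{\beta\in\Pi}f_\beta^{\omega'(\beta)+1}U$. Each $\fk$-dominant $\omega'\in W\omega$ gives an irreducible highest weight $\fa$-submodule of $L_\omega$, and
\begin{equation}\label{La}
L^\fa_\omega=\bigoplus_{\omega'}Uu_{\omega'},\qquad U/J_{\omega'}\xrightarrow{\sim}Uu_{\omega'},\quad x\mapsto x^*u_{\omega'}.
\end{equation}

\subsection{Canonical bases}\label{canon}
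Let $\ff$ be the $\ZZ[q^{\pm1}]$-form of Lusztig's algebra for $\Pi$, generated by the divided powers of elements $F_\beta$, and let $\bB$ be its canonical basis \cite[Chapters 1, 14]{lu}. We grade $\ff$ by $\NN^{Q_0}$. For a word $\ii=(\beta_1,\dots,\beta_n)$ in $\Pi$, write $F_\ii=F_{\beta_1}\cdots F_{\beta_n}$. Over $\QQ(q)$, the algebra $\ff$ is the quotient of the free algebra by the radical of the form
\begin{equation}\label{form}
(F_\ii,F_\jj)=(1-q^2)^{-n}\sum_{\sigma\in S_n,\ \sigma\ii=\jj}\ \prod_{a<b,\ \sigma(a)>\sigma(b)}q^{-(\beta_a,\beta_b)}.
\end{equation}
The set $\pm\bB$ consists of the bar-invariant $b\in\ff$ with $(b,b)\in1+q\ZZ[[q]]$. Each $F_\ii$ is an $\NN[q^{\pm1}]$-combination of $\bB$. At $q=1$ we get a basis of $U$, and each of $f_\beta^kU$ and $Uf_\beta^k$ is spanned by a part of it.

Euler characteristics lead to $q=-1$ instead. Put $\varepsilon_\ii=\prod_{a<b}(-1)^{\langle\beta_a,\beta_b\rangle}$. The map $q\mapsto-q$, $F_\ii\mapsto\varepsilon_\ii F_\ii$ is compatible with (\ref{form}), with the bar involution and with divided powers. So it preserves $\pm\bB$. We identify $\CC\otimes\ff|_{q=-1}$ with $U$ by $F_\ii\mapsto\varepsilon_\ii f_\ii$. The image of $\bB$, still denoted by $\bB$, is the usual canonical basis up to signs.

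\subsection{Vertex operators}\label{vertex}
Let $\eta$ be an integral weight of $\fk$. Consider the lattice Fock space $\bigoplus_{\chi\in\eta+\ZZ\Pi}\CC[h(-k)]\,e^\chi$, where $h$ runs over the Cartan subalgebra of $\fk$ and $k>0$. By Frenkel and Borcherds \cite{bo}, the residues of the vertex operators $Y(e^{\pm\beta},z)$, $\beta\in\Pi$, define an action of $\fk$ on it.

This action preserves the degree $\frac12(\chi,\chi)+\deg$, where $\deg h(-k)=k$. Hence it is integrable, and all weights $\chi$ of $U(\fk)e^\eta$ satisfy $(\chi,\chi)\le(\eta,\eta)$. In particular, if $\eta$ is conjugate to a dominant (resp.\ antidominant) weight, then $U(\fk)e^\eta$ is the irreducible highest (resp.\ lowest) weight module with extremal weight $\eta$.

Take an infinite alphabet $t_\beta=(t_{\beta,1},t_{\beta,2},\dots)$ for each $\beta\in\Pi$, and identify $-\beta(-k)$ with its $k$-th power sum. The product formula for vertex operators gives $xe^\eta=\pm p_x\,e^{\eta+\operatorname{wt}x}$. Here the sign depends only on the weight of $x$, the map $x\mapsto p_x$ is linear, and
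\begin{equation}\label{px}
p_{F_\ii}=\res\ \prod_az_a^{-\eta(\beta_a)}\prod_{a,r}(1-t_{\beta_a,r}z_a)^{-1}\prod_{a<b}(z_a-z_b)^{(\beta_a,\beta_b)} .
\end{equation}
The symbol $\res$ means the coefficient of $(z_1\cdots z_n)^{-1}$ in the expansion for $1\gg|z_1|\gg\dots\gg|z_n|$. For dominant $\omega'$, we write $p_x(1^{\omega'})$ for the value of $p_x$ when $\omega'(\beta)$ letters of each $t_\beta$ are $1$ and the others are $0$.

\section{Admissible modules}\label{adm}
In this section we classify the simple equivariant $D$-modules with finite multiplicities. The quiver has no framing, $R=R_\alpha$ is its representation space of dimension $\alpha$, and $G=G_\alpha$.

Let $\cD_\alpha$ be the $(G,\lambda)$-equivariant derived category of $D(R)$-modules. Twisting by characters and partial Fourier transforms show that it depends only on the graph and on $\lambda$ modulo $\ZZ^{Q_0}$. We always choose an orientation without oriented cycles.

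A finitely generated equivariant module $M$ is {\it admissible} if $\dim(\tau\otimes M)^G<\infty$ for every finite dimensional $G$-module $\tau$. The isotypic components of $\gr M$ are finitely generated graded $\CC[T^*R]^G$-modules. So $M$ is admissible exactly when $\gr M$ is supported on the variety $\Lambda_\alpha\subseteq\mu^{-1}(0)$ of nilpotent representations. This variety is Lagrangian \cite{lu91}, so admissible modules are holonomic.

The functor $(\tau\otimes-)^G$ is represented by a projective module $P_\tau$. A simple admissible module on $R_{\alpha'}\times R_{\alpha''}$ is determined by a finite dimensional simple module over some $\operatorname{End}P_{\tau'}\otimes\operatorname{End}P_{\tau''}$. Hence it is an external product of simple admissible modules.

\subsection{Induction and restriction functors}\label{indres}
Fix a decomposition $V=V^1\oplus\dots\oplus V^n$. Let $P$ be the stabilizer of the flag $V^1\subseteq V^1\oplus V^2\subseteq\cdots$, with Levi subgroup $G^0$ and nilpotent radical $\fu$. Write $R=R^+\oplus R^0\oplus R^-$, where $R^{\geq0}=R^+\oplus R^0$ consists of the representations preserving the flag. Put
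$$E_+=R^+\oplus(R^{\geq0})^\perp\subseteq R\oplus R^*\subseteq D(R).$$
This is a $P$-stable space of commuting operators.

In the diagram of stacks $R^0/G^0\xleftarrow{\mathsf r}R^{\geq0}/P\xrightarrow{\mathsf p}R/G$, the map $\mathsf r$ is smooth and $\mathsf p$ is projective. Let $\Ind$ be the $t$-exact pullback along $\mathsf r$ followed by $\mathsf p_*$, and let $\Res$ be its right adjoint. We write $M'*M''=\Ind(M'\boxtimes M'')$. Pushforwards are computed by de Rham complexes, and $!$-restrictions by Koszul complexes. This gives the following descriptions of the underlying complexes.
\begin{itemize}
\item[(I)] $\Ind N$ is $R\Gamma(G/P,\Omega^\bullet\otimes\mathcal V)[\dim\fu]$, where $\mathcal V$ is a homogeneous bundle whose fiber, as a $G^0$-module, is $N\otimes S((R^+)^*\oplus R^-)\otimes\det R^-$.
\item[(R)] Up to a shift and a character, $\Res M$ is the Koszul complex $K(M)=\Lambda^\bullet E_+^*\otimes M$. This holds in the derived category of $P$-modules, because $D$-modules on $R^0/P$ and on $R^0/G^0$ are the same.
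\end{itemize}

\begin{lemma}\label{preserve}
The functors $\Ind$ and $\Res$ send admissible modules to complexes with admissible cohomology.
\end{lemma}
\begin{proof}
Both functors preserve holonomicity, so only the multiplicities need checking. In (I), the scalars on the spaces $V^a$ act on $N$ by a fixed character. So only a finite dimensional part of the symmetric algebra contributes to a given multiplicity.

In (R), the Koszul cohomology of $\gr M$ is a coherent sheaf on the space of block triangular representations of the double quiver, supported on the nilpotent ones. The $G^0$-invariant functions on this space depend only on the diagonal blocks, which are nilpotent on the support. So the $G^0$-multiplicities are finite.
\end{proof}

\subsection{Reflection functors}
Let $i$ be a source, and let $R^\circ\subseteq R$ be the locus where $V_i\to\bigoplus_{t(a)=i}V_{h(a)}$ is injective. Reverse the arrows at $i$, and let $R'^\circ\subseteq R'_{s_i\alpha}$ be the locus where the total map to the vertex $i$ is surjective. Taking the cokernel identifies $R^\circ/G_\alpha$ with $R'^\circ/G_{s_i\alpha}$, and the twist $\lambda$ with $s_i\lambda$.

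\begin{lemma}\label{reflect}
The resulting bijection between simple modules not vanishing on $R^\circ$ and simple modules not vanishing on $R'^\circ$ preserves admissibility. If $\lambda_i\notin\ZZ$, we obtain a $t$-exact equivalence between $\cD_\alpha$ for $\lambda$ and $\cD_{s_i\alpha}$ for $s_i\lambda$. The latter is understood to be zero if $s_i\alpha\not\geq0$.
\end{lemma}
\begin{proof}
The variety $X=R^\circ/\GL(V_i)$ is the product of a Grassmannian and a vector space, and it is the same for both quivers. Let $G''=\prod_{j\neq i}\GL(V_j)$. We claim that a simple $M$ not vanishing on $R^\circ$ is admissible exactly when its singular support in $T^*X$ lies over the origin of $\operatorname{Spec}\CC[T^*X]^{G''}$. The condition is necessary because this ring is finite over $\CC[T^*R]^G$. It is sufficient because $M\subseteq\Gamma(R^\circ,M)$ and $T^*X$ is proper over an affine variety.

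A point outside $R^\circ$ has the simple representation at $i$ as a direct summand. Scaling this summand gives a $\CC^\times$ in the stabilizer on which the twist is $\lambda_i$. So, if $\lambda_i\notin\ZZ$, every equivariant complex supported outside $R^\circ$ is zero. The same holds for $R'^\circ$.
\end{proof}

\begin{lemma}\label{cusp}
Let $\beta\in\Pi$.
\begin{itemize}
\item[(a)] The heart of $\cD_{m\beta}$ is semisimple, with one simple object $C_{m\beta}$. This object is admissible, and $\Ext^\bullet(C_{m\beta},C_{m\beta})=H^\bullet(B\GL_m)$.
\item[(b)] $\beta$ is not a sum of two or more nonzero vectors $\alpha'$ with $\cD_{\alpha'}\neq0$.
\item[(c)] If the scalars act on $\tau$ with weight $\lambda\cdot\beta$, then $\dim(\tau\otimes C_\beta)^G=\dim\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
Non-integral reflections reduce (a) and (b) to the case of a simple root, where they are clear.

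For (c), write $P_\tau=C_\beta^{\oplus m(\tau)}$, so that $m(\tau)$ is the dimension in question. Since $\beta$ is a real root, for generic $\theta$ the stable locus in $\mu^{-1}(0)$ is a single free orbit of $G/\CC^\times$ \cite{cv}. Along it the moment map of $G/\CC^\times$ is a submersion. So the characteristic cycle of $P_\tau$ contains this orbit with multiplicity $\dim\tau$. If $c$ is the multiplicity for $C_\beta$, then $c\,m(\tau)=\dim\tau$. As $\beta$ is indivisible, we can take $\tau$ of dimension one. Hence $c=1$.
\end{proof}

\subsection{Simple admissible modules}
Let $\mathcal K$ be the split Grothendieck group of finite sums of shifts of simple admissible modules, over all $\alpha$, with $q$ acting by the shift. The decomposition theorem and the hard Lefschetz theorem hold for semisimple holonomic modules \cite{mo}. So $*$ makes $\mathcal K$ a ring, and the involution fixing the simples and inverting $q$ is a ring automorphism. Put $C_\ii=C_{\beta_1}*\dots*C_{\beta_n}$.

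\begin{prop}\label{basis}
There is an embedding $\ff\to\mathcal K$ with $F_\ii\mapsto[C_\ii]$. It sends each $b\in\bB$ to the class of a simple module $M_b$.
\end{prop}
\begin{proof}
Define a bilinear form on $\mathcal K$ by $\{M,M'\}=\sum_kq^k\dim\Ext^k(M,M')$ for simple $M,M'$. These values lie in $\delta_{M,M'}+q\ZZ[[q]]$, so $\{x,x\}\neq0$ for $x\neq0$. The classes $[C_\ii]$ are bar-invariant, so the same formula computes $\{C_\ii,C_\jj\}$.

We evaluate it by adjunction and the Mackey filtration of $\Res\circ\Ind$ (compare \cite[13.1]{lu}). The pieces correspond to relative positions of two flags, that is, to matrices $(\alpha^{ab})$ of dimension vectors with row sums $\ii$ and column sums $\jj$. Each piece factors through the equivariant category of $\prod R_{\alpha^{ab}}$. By Lemma \ref{cusp}(b), only the matrices given by permutations $\sigma$ with $\sigma\ii=\jj$ contribute.

Over $R^0/G^0$, the stack of flags of type $\ii$ has relative dimension $d_\ii=-\sum_{a<b}\langle\beta_b,\beta_a\rangle$. The stack of pairs of flags in position $\sigma$ has relative dimension $d_\sigma$, given by the same sum over the pairs not inverted by $\sigma$. So $\sigma$ contributes $H^\bullet(B\CC^\times)^{\otimes n}$, starting in degree
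$$d_\ii+d_\jj-2d_\sigma=-\sum_{a<b,\ \sigma(a)>\sigma(b)}(\beta_a,\beta_b).$$
All these degrees have the same parity, so nothing cancels, and $\{C_\ii,C_\jj\}$ equals (\ref{form}). We obtain an isometric embedding over $\QQ(q)$.

By Lemma \ref{cusp}(a), $[C_\beta]^m$ is a multiple of $[C_{m\beta}]$. Comparing norms shows that $F_\beta^{(m)}\mapsto[C_{m\beta}]$. So each $b\in\bB$ goes to a bar-invariant element of $\mathcal K$ with norm in $1+q\ZZ[[q]]$, that is, to plus or minus a simple. The sign is plus, since the $F_\ii$ have nonnegative coefficients in both bases.
\end{proof}

We need two lemmas to see that there are no other simples. The first plays the role of the long wall-crossing argument in \cite{bl}. The second adapts the weight window argument of \cite{sv}.

\begin{lemma}\label{unstable}
Suppose $\alpha\ne0$ and $(\alpha,\alpha)\leq0$. For every simple admissible $M$ there is a character $\theta$ with $\theta\cdot\alpha=0$ such that, for each $\tau$, we have $(\tau\otimes M)^{G,N\theta}=0$ for $N\gg0$.
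\end{lemma}
\begin{proof}
Take $\theta$ generic and sufficiently divisible with $\theta\cdot\alpha=0$. If the support of $\gr M$ has no $\theta$-semistable points, then $\theta$ works. Otherwise we show that $-\theta$ works.

Choose a $G$-stable good filtration such that $\gr M$ has no embedded components. One obtains it by writing $M$ as the holonomic dual of its dual. Let $Z$ be a component of the support meeting the semistable locus. Suppose that its image in $\mu^{-1}(0)^{\theta-ss}/\!/G$ is a point. Since $Z$ is coisotropic, this point is a symplectic leaf. But the leaves are the strata by representation type \cite{bs}. The stable summands have dimension vectors $\alpha'$ proportional to $\alpha$, so they move in moduli of dimension $2-(\alpha',\alpha')>0$. This is a contradiction.

Hence the coherent sheaf $\mathcal F$ on the GIT quotient defined by $\tau\otimes\gr M$ has projective support and no zero-dimensional associated points. So $H^0(\mathcal F(-N))=0$ for $N\gg0$. Being simple, $M$ embeds into the sections of its microlocalization over the semistable locus. A nonzero element of $(\tau\otimes M)^{G,-N\theta}$ would therefore have a nonzero symbol in $H^0(\mathcal F(-N))$.
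\end{proof}

\begin{lemma}\label{window}
If a simple admissible $M$ satisfies the conclusion of Lemma \ref{unstable}, then it is a quotient of $H^0(\Ind\Res M)$ for some decomposition $V=V^1\oplus V^2$ with both summands nonzero.
\end{lemma}
\begin{proof}
Let $\tau_\chi$ be the irreducible $G$-module of highest weight $\chi$, and let $\rho_G$ be the half sum of the positive roots of $G$. Among the $\chi$ with $(\tau_\chi\otimes M)^G\neq0$, choose one minimizing the Euclidean norm of $\gamma=\chi+\rho_G+N\theta$. By assumption this minimum tends to infinity with $N$, while the sum of the coordinates of $\gamma$ is always $\lambda\cdot\alpha$. So for large $N$ the coordinates split into two nonempty groups, the first exceeding the second by more than $\dim R$. Let $V=V^1\oplus V^2$ be the corresponding decomposition. Then $P$ is a standard parabolic subgroup.

Put $S=\tau_\chi^\fu$ and $\Psi(X)=H_0(\fu,S\otimes K(X))^{G^0}$, where we take hyperhomology. The projection $K(X)\to X$ gives a natural map
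$$\Psi(X)\longrightarrow H_0(\fu,S\otimes X)^{G^0}=(\tau_\chi\otimes H^0X)^G ,$$
the equality being Kostant's theorem.

We claim that this map is bijective for $X=M$. For $k>0$, an irreducible constituent $S'$ of $S\otimes\Lambda^kE_+^*$ has highest weight $\chi+\sigma$, where $\sigma$ is a sum of $k\leq\dim R$ weights of $\Hom(V^1,V^2)$. The size of the gap gives $|\gamma+\sigma|<|\gamma|$. By Kostant's theorem, $H_\bullet(\fu,S'\otimes M)^{G^0}\neq0$ would force $(\tau_\psi\otimes M)^G\neq0$ for some $\psi$ with $\psi+\rho_G$ conjugate to $\chi+\sigma+\rho_G$. This contradicts the choice of $\chi$, and the claim follows.

By (R), the functor $\Psi$ factors through $\Res$, which turns the counit $\Ind\Res M\to M$ into a split epimorphism. So $\Psi(\Ind\Res M)\to\Psi(M)$ is onto. By naturality, $H^0(\Ind\Res M)\to M$ is nonzero.
\end{proof}

\begin{prop}\label{exhaust}
Every simple admissible module is one of the $M_b$.
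\end{prop}
\begin{proof}
Equivalently, there are at most $\dim U_\alpha$ simple admissible modules. We use induction on $\sum\alpha_i$, for all $\lambda$ and all orientations. By Lemma \ref{preserve} and induction, for a proper decomposition all composition factors of $\Ind\Res M$ are among the $M_b$. So the last two lemmas settle the case $(\alpha,\alpha)\leq0$.

Otherwise $(\alpha,\epsilon_i)>0$ for some $i$, which we make a source. If $\lambda_i\notin\ZZ$, apply Lemma \ref{reflect} and induction. Suppose that $\lambda_i\in\ZZ$, so that $\epsilon_i\in\Pi$. We may assume $\alpha\notin\ZZ\epsilon_i$.

Let $M$ vanish on $R^\circ$, and let $k>0$ be the minimal dimension of the kernel at $i$ on its support. Take $\dim V^1=k\epsilon_i$. Then $R^+=0$, and $\mathsf p$ is a closed embedding over the open set where the kernel has dimension at most $k$. The counit $\Ind\Res M\to M$ is an isomorphism over this set. So $M$ is a composition factor of some $C_{k\epsilon_i}*M_{b'}$, and $M=M_b$ with $b\in f_iU$.

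The other admissible simples correspond to admissible simples of dimension $s_i\alpha$ not vanishing on $R'^\circ$. By induction these are of the form $M_b$. Here $b\notin Uf_i$, since every complex $X*C_{\epsilon_i}$ vanishes on $R'^\circ$. So the total number is at most $\dim(f_iU)_\alpha+\dim(U/Uf_i)_{s_i\alpha}$. This equals $\dim U_\alpha$ by the PBW theorem, because $s_i$ permutes the positive roots of $\fk$ other than $\epsilon_i$.
\end{proof}

\section{Dimensions}\label{dim}
In this section we compute the invariants of the modules $M_b$. The number $\dim M_b^G$ is the value at $b$ of the linear function on $U$ that sends $F_\ii$ to the Euler characteristic of $C_\ii^G$.

\begin{prop}\label{euler}
Let $\ii=(\beta_1,\dots,\beta_n)$ be a word in $\Pi$ with sum $\alpha$, where $\lambda\cdot\alpha=0$. The Euler characteristic of $C_\ii^G$ is
\begin{equation}\label{residue}
\res\ \prod_az_a^{-\lambda\cdot\beta_a-\langle\alpha,\beta_a\rangle}\prod_{a<b}(z_a-z_b)^{(\beta_a,\beta_b)}.
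\end{equation}
\end{prop}
\begin{proof}
By (I), it is $(-1)^{\dim\fu}$ times the Euler characteristic of the $G^0$-invariants in
$$\Lambda^\bullet\fu^*\otimes\Lambda^\bullet\fu\otimes S((R^+)^*\oplus R^-)\otimes\det R^-\otimes(C_{\beta_1}\boxtimes\dots\boxtimes C_{\beta_n}).$$
Let $z_a$ be the scalar on $V^a$. By Lemma \ref{cusp}(c), we may replace the last factor by $\prod z_a^{-\lambda\cdot\beta_a}$, replace the others by their characters in the $z_a$, and take the constant term.

Fix $a<b$, and put $y=z_b/z_a$ and $d=\beta_a\cdot\beta_b$. The weight $y$ has multiplicity $d$ in $\fu^*$, multiplicity $d-\langle\beta_b,\beta_a\rangle$ in $(R^+)^*$, and multiplicity $d-\langle\beta_a,\beta_b\rangle$ in $R^-$. So this pair contributes
$$(-1)^d(1-y)^d(1-y^{-1})^d(1-y)^{(\beta_a,\beta_b)-2d}\,y^{d-\langle\beta_a,\beta_b\rangle}=(z_a-z_b)^{(\beta_a,\beta_b)}z_a^{-\langle\beta_b,\beta_a\rangle}z_b^{-\langle\beta_a,\beta_b\rangle}.$$
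Multiply over all pairs and use $\langle\beta_a,\beta_a\rangle=1$.
\end{proof}

Now we restore the framing. Add to $Q$ a vertex $\infty$ and $w_i$ arrows from $i$ to $\infty$. Put $\alpha=(v,1)$ and $\lambda_\infty=-\lambda\cdot v$. Equivariant modules for the new quiver are the $(G,\lambda)$-equivariant modules of Section \ref{qqv}. For $\beta\in\ZZ^{Q_0}$ we have $\lambda\cdot\beta+\langle\alpha,\beta\rangle=\eta(\beta)$ and $(\alpha,\beta)=-\nu(\beta)$.

Let $\tilde\Pi$ be the set of Section \ref{roots} for the new quiver. Its elements with coefficient $0$ at $\infty$ form $\Pi$. The real roots with coefficient $1$ form the orbit $W\epsilon_\infty$. They are the vectors $\gamma=(v',1)$ with $\omega'=\omega-v'\in W\omega$, and $(\gamma,\beta)=-\omega'(\beta)$.

Such an integral root $\gamma$ lies in $\tilde\Pi$ exactly when $\omega'$ is $\fk$-dominant. Dominance is necessary by Section \ref{roots}. Conversely, assume it, and write $\gamma=\gamma'+\kappa$ with $\gamma'\in\tilde\Pi$ and $\kappa\in\NN\Pi$. Comparing norms gives $(\gamma,\kappa)+(\gamma',\kappa)=0$, so both terms vanish. Then $s_{\gamma'}\gamma=\kappa-\gamma'$ is negative, and hence $\gamma=\gamma'$.

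Let $\omega'\in W\omega$ be $\fk$-dominant, and let $b\in\bB$ have degree $v-v'$. By (\ref{form}), $(F_\gamma b,F_\gamma b)=(b,b)/(1-q^2)$. So $F_\gamma b$ lies in the canonical basis for $\tilde\Pi$. Denote the corresponding simple module by $M(\omega',b)$.

\begin{prop}\label{framed}
We have $\dim M(\omega',b)^G=p_b(1^{\omega'})$. If $\xi(\beta)\geq0$ for all $\beta\in\Pi$, then no other simple admissible module has nonzero invariants.
\end{prop}
\begin{proof}
The function in (\ref{residue}) is homogeneous of degree $-n$. For a word starting with $\gamma$ we may therefore set $z_1=1$, and we get (\ref{px}) evaluated at $1^{\omega'}$.

For a word starting with $\beta\in\Pi$, the expansion has degree at most $-\eta(\beta)+(\beta,\alpha-\beta)=-\xi(\beta)-2$ in $z_1$. So its residue is zero. The span of these words is spanned by a part of the canonical basis, and the elements $F_\gamma b$ span the quotient by it. Hence every canonical basis element not of the form $F_\gamma b$ lies in this span.
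\end{proof}

\section{Non-vanishing}\label{nonvan}
In this section we decide when $p_b(1^{\omega'})$ is zero. The question involves only $\fk$. We therefore work with a quiver having a finite vertex set $\Pi$ and the Cartan matrix of $\fk$. The letters $v,\omega,R,G,V,W$ refer to this quiver until the end of the section.

\begin{theorem}\label{key}
Let $\eta$ be an integral weight, $\omega$ a dominant weight, and $b\in\bB$ an element of degree $v\in\NN^\Pi$. Suppose that $\xi=\eta+\omega-v$ is dominant. Then
$$p_b(1^\omega)=0\quad\Longleftrightarrow\quad b\in J_\omega+\Ann_U(e^\eta).$$
\end{theorem}

The right hand side is a subspace whose codimension can be large, while the left hand side is one linear condition. So the statement depends on $b$ being a canonical basis element. What we use is that its characteristic cycle is effective.

\subsection{Integrals over Lagrangian components}
Let $A$ be the preprojective algebra modulo the paths of length greater than $\sum v_i$. Let $S_i$ be its simple modules and $I_i$ their injective hulls. Put $I^\omega=\bigoplus I_i\otimes W_i$, where $\dim W_i=\omega(\epsilon_i)$.

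For an irreducible component $Z$ of $\Lambda_v$, let $Z_\omega$ be the projective variety of submodules of $I^\omega$ that are isomorphic to a point of $Z$ (compare \cite{st}). An $A$-linear map $V\to I^\omega$ is the same as a graded linear map $V\to W$. So $Z_\omega$ is the quotient by $G$ of an open subset of $Z\times\bigoplus\Hom(V_i,W_i)$. It is irreducible or empty. It is empty exactly when, for some $i$, we have $\dim\Hom(S_i,V)>\omega(\epsilon_i)$ on all of $Z$.

Let $T$ be the maximal torus of $\prod\GL(W_i)$, with weights $t_{i,r}$ on $W_i^*$. Let $E$ be the bundle on $Z_\omega$ with fiber
$$\Hom_A(V,I^\xi)=\bigoplus_i(V_i^*)^{\oplus\xi(\epsilon_i)},$$
and let $e(E)$ be its $T$-equivariant Euler class. Proposition \ref{basis} with the zero twist gives a characteristic cycle map $\Ch$ from $U_v$ to the span of the components of $\Lambda_v$. It sends $\bB$ to effective cycles.

\begin{lemma}\label{integral}
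If $\Ch(x)=\sum c_Z[Z]$, then the restriction of $p_x$ to $\omega(\epsilon_i)$ letters of each alphabet $t_i$ is
\begin{equation}\label{chern}
\sum_Zc_Z\int_{Z_\omega}e(E).
\end{equation}
The map $\Ch$ is bijective, and it sends $J_\omega\cap U_v$ onto the span of the $Z$ with $Z_\omega=\emptyset$.
\end{lemma}
\begin{proof}
It suffices to prove (\ref{chern}) for $x=F_\ii$ with $\ii=(i_1,\dots,i_n)$. Now $P$ is a Borel subgroup and $R^0=0$. The complex $C_\ii$ is the pushforward to $R$ of the delta module of $G\times_PR^+\subseteq G/P\times R$. The conormal bundle of this subvariety is $G\times_PE_+$. The moment map is a section over it of the pullback of $T^*(G/P)=G\times_P\fu$, and the associated graded of the relative de Rham complex is the Koszul complex of this section. So $\Ch(F_\ii)$ is the pushforward to $\Lambda_v$ of the localized Euler class of the bundle $\fu$.

Multiply by $\bigoplus\Hom(V_i,W_i)$, restrict to the locus where the maps $V_i\to W_i\oplus\bigoplus_{i\to j}V_j$ are injective, and divide by $G$. Here the sum is over the arrows of the double quiver. We find that (\ref{chern}) equals $\int_{\mathcal P}e(\fu)e(E)$, where $\mathcal P$ is the quotient by $P$ of the corresponding locus in $E_+\times\bigoplus\Hom(V_i,W_i)$.

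The variety $\mathcal P$ is a tower of projective bundles. At step $b$, with $i=i_b$ and $V^{<b}=V^1\oplus\dots\oplus V^{b-1}$, we choose a line $V^b$ in
$$\Big(W_i\oplus\bigoplus_{i\to j}V_j^{<b}\Big)\Big/V_i^{<b}.$$
Put $y_a=c_1((V^a)^*)$. Then $e(\fu)=\prod_{a<b,\ i_a=i_b}(y_b-y_a)$ and $e(E)=\prod y_a^{\xi(\epsilon_{i_a})}$. By the pushforward formula for projective bundles, the integral is the coefficient of $(y_1\cdots y_n)^{-1}$ in
$$\prod_ay_a^{\xi(\epsilon_{i_a})}\prod_{a,r}(y_a-t_{i_a,r})^{-1}\prod_{a<b}(y_b-y_a)^{(\epsilon_{i_a},\epsilon_{i_b})},\qquad|t|\ll|y_1|\ll\dots\ll|y_n|.$$
The substitution $y_a=1/z_a$ turns this into (\ref{px}).

If $\Ch(x)=0$, taking $\omega$ large in (\ref{chern}) gives $xe^\eta=0$ for all dominant $\eta$. So $x=0$. By \cite[Theorem 5.3.2]{ks}, the components of the varieties $\Lambda_v$ form the crystal $B(\infty)$. In particular, for every $k\geq0$, the number of $Z\subseteq\Lambda_v$ on which $\dim\Hom(S_i,V)\geq k$ is $\dim(f_i^kU)_v$. The description of $\Ch(F_\ii)$ above shows that $\Ch$ maps $f_i^kU$ into the span of these components. Being injective, it maps onto this span.
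\end{proof}

\subsection{Maps between injective modules}
Put $H=\Hom_A(I^\omega,I^\xi)$ and
$$Y_\omega=\{(V,\phi)\in Z_\omega\times H:\ V\subseteq\ker\phi\}.$$
Since $I^\xi$ is injective, the restriction map $H\to\Hom_A(V,I^\xi)$ is onto. So $Y_\omega$ is the kernel of a surjection from a trivial bundle to $E$. In particular, it is irreducible when $Z_\omega\neq\emptyset$.

The pushforward of $[Y_\omega]$ along the proper map $Y_\omega\to H$ has equivariant class $\int_{Z_\omega}e(E)$. So this integral is zero if the map is not generically finite. Otherwise its value at $t_{i,r}=1$ is the degree of the map times the degree of its image, which is a cone in $H$. This value is positive.

If $\zeta$ is dominant, replacing $\omega$ by $\omega+\zeta$ with $\eta$ fixed replaces $\xi$ by $\xi+\zeta$.

\begin{lemma}\label{schur}
Suppose that $Z_\omega\neq\emptyset$. If $Y_{\omega+\zeta}$ is generically finite over $\Hom_A(I^{\omega+\zeta},I^{\xi+\zeta})$, then $Y_\omega$ is generically finite over $H$.
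\end{lemma}
\begin{proof}
Write a map $\phi':I^\omega\oplus I^\zeta\to I^\xi\oplus I^\zeta$ as a block matrix $(\phi_{kl})$. Consider the open subset of $Y_{\omega+\zeta}$ where $\phi_{22}$ is invertible. It contains $(V,0\oplus\mathrm{id})$ for any $V\in Z_\omega$, so it is dense. Hence some $\phi'$ with invertible $\phi_{22}$ has a finite nonempty fiber.

The Schur complement $\phi=\phi_{11}-\phi_{12}\phi_{22}^{-1}\phi_{21}\in H$ satisfies $\ker\phi\cong\ker\phi'$ as $A$-modules. A fiber consists of the submodules of the kernel that are isomorphic to a point of $Z$. So the fiber over $\phi$ is also finite and nonempty. Since $Y_\omega$ is irreducible, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The linear function $x\mapsto p_x(1^\omega)$ on $U_v$ vanishes on $\Ann_U(e^\eta)$ by definition, and on $J_\omega$ by Lemma \ref{integral}.

Conversely, put $x_Z=\Ch^{-1}[Z]$ and write $b=\sum c_Zx_Z$ with $c_Z\geq0$. All the numbers $p_{x_Z}(1^\omega)$ are nonnegative. So if $p_b(1^\omega)=0$, then $p_{x_Z}(1^\omega)=0$ whenever $c_Z>0$. Take such a $Z$. If $Z_\omega=\emptyset$, then $x_Z\in J_\omega$. Otherwise $Y_\omega\to H$ is not generically finite, and by Lemma \ref{schur} the same is true for every $\omega+\zeta$. Then $p_{x_Z}$ vanishes in any number of letters, so $x_Ze^\eta=0$.
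\end{proof}

\section{Description of $K_0(\cA_\lambda(v,w)\modd_{\fin})$}\label{K0}
In this section we return to the quiver $Q$ and prove the results stated in the introduction.

\subsection{Global sections}
Take $\theta=(1,\dots,1)$.

\begin{theorem}\label{simples}
Let $Q$ be any quiver without loops, and suppose that $\xi(\beta)\geq0$ for all $\beta\in\Pi$.
\begin{itemize}
\item[(a)] The simple $\cA^\theta_\lambda$-modules supported on $\rho^{-1}(0)$ are the $\pi^\theta M(\omega',b)$ with $b\notin J_{\omega'}$. They correspond to the basis $b^*u_{\omega'}$ of $L^\fa_\omega[\nu]$.
\item[(b)] The complex $R\Gamma(\pi^\theta M(\omega',b))$ lies in degree zero and has dimension $p_b(1^{\omega'})$. It vanishes exactly when $b\in J_{\omega'}+\Ann_U(e^\eta)$.
\item[(c)] The nonzero modules in (b) are the finite dimensional simple $\cA_\lambda(v,w)$-modules, each occurring once.
\end{itemize}
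\end{theorem}
\begin{proof}
By (A1), a coherent module supported on $\rho^{-1}(0)$ has the form $\pi^\theta M$. Replace $M$ by its image in the sections of its microlocalization over the semistable locus. Then $M$ is admissible, since $\rho^{-1}(0)$ is projective. So the simples in (a) come from the simple admissible $M$ with $\pi^\theta M\neq0$, that is, with $M^{G,N\theta}\neq0$ for $N\gg0$.

Apply Proposition \ref{framed} and Theorem \ref{key} to $\lambda+N\theta$. For large $N$, the annihilator of $e^{\eta+N\theta}$ is zero in the relevant degrees. Together with (\ref{La}), this proves (a). Applying the same results to $\lambda$, we also see that a simple admissible module without $N\theta$-semi-invariants for $N\gg0$ has no invariants.

Let $M$ be admissible. Take the $G$-finite part of the \v Cech complex of its microlocalization, for a cover of the semistable locus by non-vanishing loci of homogeneous semi-invariants. Let $X$ be a cohomology module of the cone of the map from $M$ to this complex. It is an equivariant $D(R)$-module. Passing to the associated graded and using Serre's theorems, we see that $X$ has finite multiplicities and that $X^{G,N\theta}=0$ for $N\gg0$. So no simple subquotient of $X$ has invariants, and $X^G=0$. Thus $R\Gamma(\pi^\theta M)=M^G$. Now (b) follows from Proposition \ref{framed} and Theorem \ref{key}.

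The nonzero modules in (b) are simple and pairwise non-isomorphic already over $\cA^0_\lambda$. By (A2) and the vanishing of higher cohomology, every finite dimensional module $L$ equals $\Gamma(\Loc L)$. So its composition factors are among the modules in (b).
\end{proof}

We use (a) to identify the Grothendieck group of modules supported on $\rho^{-1}(0)$ with $L^\fa_\omega[\nu]$. In \cite{bl} such an identification is made through characteristic cycles on $\cM^\theta(v,w)$. The count does not require comparing the two.

\subsection{Demazure modules}
We consider three cases.
\begin{itemize}
\item[(i)] $\eta$ is conjugate to a dominant weight of $\fk$.
\item[(ii)] $\fk$ is a product of affine algebras, and $\eta$ has negative level on each.
\item[(iii)] $\fk$ is a product of affine algebras, and $\eta$ has level zero on each.
\end{itemize}
Let $\mathcal I_\eta\subseteq U$ be the left ideal generated by the elements $f_\beta^{\max(0,\eta(\beta))+1}$ for all positive real roots $\beta$ of $\fk$. In case (ii) we add the negative imaginary root spaces to the generators.

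\begin{prop}\label{demazure}
In each case, $\mathcal I_\eta$ is spanned by a part of $\bB$. For $\omega$ and $b$ as in Theorem \ref{key}, we have $b\in J_\omega+\Ann_U(e^\eta)$ if and only if $b\in J_\omega+\mathcal I_\eta$.
\end{prop}
\begin{proof}
Let $V(\eta)$ be Kashiwara's extremal weight module at $q=1$, with generator $u_\eta$. By \cite[Section 8.2]{kas}, the map $b\mapsto bu_\eta$ kills a part of $\bB$ and sends the rest injectively, up to signs, into the global basis. Moreover, $V(\eta)$ depends only on the Weyl group orbit of $\eta$. So the first claim follows once we show that $\mathcal I_\eta=\Ann_U(u_\eta)$. The inclusion $\subseteq$ holds because $u_\eta$ is extremal. In cases (i) and (ii) we have $V(\eta)=U(\fk)e^\eta$ by Section \ref{vertex}, so the second claim follows as well.

\textbf{Case (i).} Write $\eta=\sigma\eta^+$ with $\eta^+$ dominant. Let $X^\sigma$ be the closure of the cell $N^-\sigma B/B$ in the thick flag manifold. By \cite{kato}, it is normal, and every section over it of the line bundle of $\eta^+$ comes from a linear function on $V(\eta)$.

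Let $\psi$ be an element of the graded dual $U^*=\CC[N^-]$ vanishing on $\mathcal I_\eta$. Then $\psi(n\exp(tf_\beta))$ has degree at most $\max(0,\eta(\beta))$ in $t$. In particular, $\psi$ is right invariant under $N^-\cap\sigma B\sigma^{-1}$, so it defines a section over the cell. Each boundary divisor has the form $X^{s_\beta\sigma}$. Its general point is the point at infinity of a curve $n\exp(tf_\beta)\sigma B$, on which the line bundle has degree $\eta(\beta)\geq0$. The bound on the degree of $\psi$ shows that there is no pole along this divisor. So the section extends to $X^\sigma$, and $\psi$ vanishes on $\Ann_U(u_\eta)$.

\textbf{Case (ii).} Here $Uu_\eta$ is a finite dimensional Demazure module. The equality $\mathcal I_\eta=\Ann_U(u_\eta)$ is its presentation, due to Joseph, Polo and Mathieu; see \cite[Section 2.3]{fl}.

\textbf{Case (iii).} All the modules below are tensor products over the factors of $\fk$, so we describe them for one factor. Let $\fk_0$ be the corresponding simple Lie algebra, and let $\eta^+=\sum m_j\varpi_j$ be the $\fk_0$-dominant conjugate of $\eta$. By \cite[Theorem 1]{nak}, $V(\eta)$ is a free module over the representation ring $\mathcal R$ of $\prod\GL_{m_j}$, which commutes with $[\fk,\fk]$. Its global basis consists of the products $s\,g$, where $s$ is an irreducible character and $g$ runs over a finite $\mathcal R$-basis.

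Evaluating characters at a suitable central element gives a quotient $\bar V$ of $V(\eta)$, the local Weyl module of $\fk_0[t^{\pm1}]$ at $t=1$. By \cite{fl}, as a module over $\fk_0[z]$ with $z=t-1$, it is the level one Demazure module generated by the extremal vector of weight $\eta^+$. The image of $s\,g$ in $\bar V$ is a nonzero multiple of the basis vector $\bar g$.

The defining relations of the generalized global Weyl module of weight $\eta$ are among the generators of $\mathcal I_\eta$. By \cite{fm,fmo}, this module is free of rank $\dim\bar V$ over the polynomial part of $\mathcal R$. Its quotient $Uu_\eta$ has the same rank, since it maps onto $\bar V$. So the two coincide, and $\mathcal I_\eta=\Ann_U(u_\eta)$. Also $\mathcal I_\eta e^\eta=0$, by the bound on weights in Section \ref{vertex}.

Since $\delta$ is orthogonal to $\eta$ and to all roots, the coefficients of $Y(e^\delta,z)=e^\delta\exp(\sum_k\delta(-k)z^k/k)$ commute with $[\fk,\fk]$ on the part of the Fock space generated by the roots. Specialize this series to $1+z$. We obtain the lattice realization of a level one module, on which $x\otimes t^k$ acts as $x\otimes(1+z)^k$. So there is a $U$-linear map $Ue^\eta\to\bar V$ sending $e^\eta$ to the image of $u_\eta$.

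Now let $b\in J_\omega+\Ann_U(e^\eta)$ and $b\notin\mathcal I_\eta$. Then $bu_\eta=\pm s\,g$, and the map just constructed shows that $\bar g\in\sum_if_i^{\omega(\epsilon_i)+1}\bar V$. The $\mathcal R$-submodule $f_i^kV(\eta)$ is spanned by the global basis elements with $\varepsilon_i\geq k$. Hence $\varepsilon_i(bu_\eta)>\omega(\epsilon_i)$ for some $i$. In the notation of \cite{kas}, the crystal element of $bu_\eta$ is $b\otimes t_\eta\otimes u_{-\infty}$, of weight $\xi-\omega$. So
$$\varepsilon_i(bu_\eta)=\max\{\varepsilon_i(b),\ \omega(\epsilon_i)-\xi(\epsilon_i)\}.$$
As $\xi$ is dominant, $\varepsilon_i(b)>\omega(\epsilon_i)$. This means that $b\in J_\omega$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\nu$ is a weight of $L_\omega$, since otherwise both sides vanish. The statement is invariant under the symmetries in (A3). We use them to make $\xi$ dominant for $\fk$.

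Suppose first that $\eta$ is negative on only finitely many elements of $\Delta_\lambda$. The same holds for $\nu$, which is conjugate to a dominant weight, and hence for $\xi$. So reflections in $\Pi$ make $\xi$ dominant, and we are in case (i). This covers finite type. It also covers affine type with $\lambda\cdot\delta\notin\QQ$, where $\Delta_\lambda$ is finite.

Now let $Q$ be affine and $\lambda\cdot\delta\in\QQ$. The integral real roots are stable under translation by a multiple of $\delta$. So $\fk$ is a product of simply laced affine algebras, whose null roots are positive multiples of $\delta$. We have $\xi(\delta)-\eta(\delta)=w\cdot\delta>0$. Passing to the opposite algebra if necessary, we may assume that $\xi(\delta)>0$, and then that $\xi$ is dominant. We are in case (i), (ii) or (iii) according as $\eta(\delta)$ is positive, negative or zero. Case (ii) is exactly the case singled out in the definition of $K_\delta$.

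By Theorem \ref{simples} and Proposition \ref{demazure}, $R\Gamma$ induces a surjection from $L^\fa_\omega[\nu]$ to $K_0(\cA_\lambda(v,w)\modd_{\fin})$. Its kernel is the weight $\nu$ part of $\bigoplus_{\omega'}\mathcal I_\eta^*u_{\omega'}$, that is,
$$K_\delta+\sum_{\beta\in\Delta_\lambda}\big(f_\beta^{\max(0,\eta(\beta))+1}L^\fa_\omega\big)[\nu].$$
In weight $\nu$, the image of $f_\beta^{k+1}$ is the sum of the $\mathfrak{sl}_2$-components with highest weight greater than $\nu(\beta)+2k$. For $k=\max(0,\eta(\beta))$ this bound is $\xi(\beta)+|\eta(\beta)|$. Since $\xi(\beta)\geq0$, the summand indexed by $\beta$ is $K_\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tensor}]
Here $\fa=\fg(Q)$ and $\Ann_U(e^\eta)=\sum_iUf_i^{\eta(\epsilon_i)+1}$. By Theorem \ref{simples}, the simples correspond to the elements of weight $\nu$ in the crystal of $L_\omega$ with $\varepsilon_i\leq\eta(\epsilon_i)$ for all $i$. By the tensor product rule for crystals, these index the copies of $L_{\eta+\nu}$ in $L_\eta\otimes L_\omega$.
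\end{proof}

\subsection{Cherednik case}
Let $Q$ be the cyclically oriented quiver with $\ell$ vertices, $v=n\delta$ and $w=\epsilon_0$. Then $\eta=\lambda$, and $\cA_\lambda(v,w)$ is the spherical rational Cherednik algebra of $G(\ell,1,n)$.

\begin{example}
Suppose that $\Delta_\lambda=\{\beta\}$, and put $m=\nu(\beta)$. The space $L^\fa_\omega[\nu]$ is nonzero only if $n=r(r+|m|)$. It is then a line in a component of highest weight $|m|+2r$. These are the rectangles of \cite{zhao}. For $r>0$, the module survives exactly when $|m|+2r\leq|2\lambda\cdot\beta+m|$.
\end{example}

\begin{example}
For $\lambda\in\NN^\ell$, the generating function in $n$ of the numbers of finite dimensional simples is the branching function of $L_{\lambda+\omega_0}$ in $L_\lambda\otimes L_{\omega_0}$. For $\ell=2$, it is the normalized character of a unitary Virasoro minimal model module \cite{gko}. For instance, $\lambda=(1,0)$ gives the Ising vacuum character $1+q^2+q^3+2q^4+2q^5+3q^6+\cdots$.
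\end{example}

\begin{example}
The term $K_\delta$ cannot be omitted. Take $\ell=2$, $n=2$ and $\lambda=(-\frac52,2)$. Then $\Pi=\{\epsilon_1,2\delta-\epsilon_1\}$, and $L^\fa_\omega[\nu]$ is the line $\fa_{-2\delta}u_\omega$. All the $K_\beta$ vanish, but $K_\delta$ is the whole line. So the algebra has no nonzero finite dimensional modules.
\end{example}

\end{document}
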